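\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Om}{\Omega}
\newcommand{\bOm}{\overline{\Omega}}
\newcommand{\pd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Prescribed collapses in the Keller--Segel system]{Chemotactic Collapses with Prescribed Locations and Multiplicities in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parabolic--elliptic Keller--Segel system describes cells that climb the gradient of a signal which they produce themselves. In a bounded planar domain, a solution that blows up in finite time forms finitely many Dirac masses. Their weights are multiples of $8\pi$ in the interior and multiples of $4\pi$ on the boundary.

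Which of these quantized measures actually occur has been known only in special cases. Earlier constructions give collapses of the smallest possible mass and, in the whole plane, a symmetric collapse of mass $16\pi$ found by Collot, Ghoul, Masmoudi and Nguyen.

We show that all of them occur. In every smooth bounded domain, any finite set of interior and boundary points, with any multiplicities, is the exact collapse pattern of a solution of mass $M$, provided that the collapses carry a total mass less than $M$. This condition is also necessary. No symmetry is assumed.

The proof uses a degree modulo two on a space of formal barycenters. Its analytic input is a blow-up criterion for atoms of exactly critical mass, which makes the blow-up time continuous on our family of data.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This article concerns the singularities of the planar chemotaxis model
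\begin{align}\label{KS}
\left\{\begin{array}{ll}
\pd_t n=\Delta n-\nb\cdot(n\nb c),&x\in\Om,\ t>0,\\
0=\Delta c-c+n,&x\in\Om,\ t>0,\\
\pd_{\boldsymbol\nu}n=\pd_{\boldsymbol\nu}c=0,&x\in\pd\Om,\ t>0,\\
n(\cdot,0)=n_0,&x\in\Om,
\end{array}\right.
\end{align}
where $\Om\subset\R^2$ is a smooth bounded domain with outer normal $\boldsymbol\nu$. The unknown $n$ is the density of the cells and $c$ is the concentration of the attractant. The mass $M=\int_\Om n\,dx$ is conserved.

System \eqref{KS} is the form taken by the model of Keller and Segel \cite{KS} when the attractant diffuses much faster than the cells. Its solutions can blow up in finite time \cite{JL,Nagai}. The relevant amount of mass at a point is
\begin{align*}
m_*(x)=\left\{\begin{array}{ll}
8\pi,&x\in\Om,\\
4\pi,&x\in\pd\Om.
\end{array}\right.
\end{align*}
Senba and Suzuki \cite{SS01} proved that if the maximal existence time $T$ is finite, then the blow-up set $S\subset\bOm$ is finite and
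\begin{align}\label{collapse}
n(\cdot,t)\,dx\wto\mu=\sum_{x\in S}m(x)\delta_x+f\,dx\qquad\text{as }t\uparrow T,
\end{align}
with $m(x)\ge m_*(x)$ and $0\le f\in L^1(\Om)$. We call $\mu$ the \emph{terminal measure} and $\sum m(x)\delta_x$ the \emph{collapse measure} of the solution. Two further restrictions are known. First, $f$ does not vanish identically \cite{OSS}; see also \cite{Horstmann}. Second, $m(x)$ is an integer multiple of $m_*(x)$, by the work of Suzuki \cite{Suzuki} and of Chen, Li and Wang \cite{CLW}. We call this integer the \emph{multiplicity} of the collapse, and we call a collapse of multiplicity one \emph{simple}.

Much less is known in the opposite direction. Herrero and Vel\'azquez \cite{HV} constructed a radial simple collapse, whose stability was studied in \cite{RS,CGMN1}. Buseghin, D\'avila, del Pino and Musso \cite{BDPM} obtained simultaneous simple collapses at finitely many given points of the whole plane. Seki, Sugiyama and Vel\'azquez \cite{SSV} predicted, by formal asymptotics, that several bubbles can collide at one point, and they pointed out analogous patterns on a straight boundary. Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN2} confirmed the prediction for two bubbles in $\R^2$, with data that are even in both variables. To our knowledge, no interior collapse of multiplicity three or more has been constructed. In a general bounded domain, we know of no construction of a multiple collapse, nor of simultaneous collapses at arbitrary given points.

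We determine all collapse measures of \eqref{KS}.

\begin{theorem}\label{thm1}
Let $\Om\subset\R^2$ be a smooth bounded domain and let $M>0$. A measure $\cA$ on $\bOm$ is the collapse measure of a solution of \eqref{KS} with mass $M$ if and only if
\begin{align}\label{quant}
\cA=\sum_{i=1}^l k_i\,m_*(y_i)\,\delta_{y_i}
\end{align}
for some $l\ge1$, distinct points $y_1,\dots,y_l\in\bOm$ and integers $k_i\ge1$, and $\cA(\bOm)<M$.
\end{theorem}

The new part is the sufficiency. We prove it in a form that also locates the initial data.

\begin{theorem}\label{thm2}
Let $\cA$ be as in \eqref{quant}, and let $0\le f\in L^1(\Om)$ with $\int_\Om f>0$. There are positive functions $n_{0,j}\in C^\infty(\bOm)$, of mass $M=\cA(\bOm)+\int_\Om f$, with the following properties.
\begin{enumerate}
\item The solution with datum $n_{0,j}$ blows up at a finite time $T_j$. Its blow-up set is $\{y_1,\dots,y_l\}$ and its collapse measure is exactly $\cA$.
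\item As $j\to\infty$, we have $T_j\to0$, and both $n_{0,j}\,dx$ and the terminal measures converge weakly to $\cA+f\,dx$.
\end{enumerate}
\end{theorem}

\begin{remark}
~
\begin{itemize}
\item For any boundary point of any smooth bounded domain, a collapse of mass $4\pi k$ at that point occurs for some solution of mass $M$ exactly when $M>4\pi k$. The same holds at interior points with $8\pi k$.
\item Collapses of different types and multiplicities can be made to happen at the same instant.
\item The proof gives no blow-up rate and no profile. For the solutions they treat, \cite{BDPM,CGMN2} give much finer information.
\end{itemize}
\end{remark}

Our construction uses no approximate solution. Its general scheme, which combines a degree argument with the continuity of the blow-up time, was introduced by Merle \cite{Merle} to prescribe the blow-up points of a semilinear heat equation. Three points require a different treatment here.
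\begin{itemize}
\item Put $N=\sum k_i$. We first produce $N$ simple collapses at distinct points near the $y_i$, and then let these points merge. The limit is useful only if all the initial data stay in one compact family. So the family must be chosen independently of the distances between the $N$ points.
\item The family consists of $N$ bumps with variable centers and weights. Bumps may coincide or disappear, so the parameter space is a space of formal barycenters, as in Bahri and Coron \cite{BC}. It is not a manifold, but its singular set has codimension at least two, which is enough for a degree modulo two.
\item Atoms of mass greater than $m_*$ cause immediate blow-up \cite{SS02}. A simple collapse has mass exactly $m_*$, so this does not prevent nearby solutions from living much longer. We prove a criterion for the critical mass, in which the density surrounding the atom overcomes the effect of the boundary curvature.
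\end{itemize}

Section \ref{sec2} sets up reflected coordinates near the boundary and proves the necessity in Theorem \ref{thm1}. Section \ref{sec3} contains the blow-up criterion. The family of initial data is built in Section \ref{sec4}, and Section \ref{sec5} completes the proof of both theorems. The topological lemma is proved in Appendix \ref{appA}.

\medskip

We write $B_r(z)$ for an open disc and $B_r=B_r(0)$. The symbol $\wto$ denotes weak convergence of measures. Constants $C$ may depend on $\Om$, on $M$ and on the coordinate chart in use, but never on the solution.

\section{Local Theory: Reflected Coordinates and Mass Quantization}\label{sec2}

The results of this section are essentially known \cite{SS01,OSS,Suzuki,CLW}. We include proofs because the boundary case of the quantization is only outlined in \cite[Section 10]{CLW}, and because the coordinates are needed later.

\subsection{Preliminaries}

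By a \emph{solution} we mean the maximal classical solution with a positive datum $n_0\in C(\bOm)$. We use the standard local theory; see \cite{Biler,SS01}. The solution is unique and positive, and it is unbounded if $T<\infty$. If $n_{0,j}\to n_0$ uniformly and $t<T$, then $T_j>t$ for large $j$ and $n_j\to n$ uniformly on $\bOm\times[0,t]$. Moreover $c>0$, and elliptic estimates with $L^1$ data \cite{BS} give
\begin{align}\label{cbound}
\|c(\cdot,t)\|_{W^{1,3/2}(\Om)}+\|c(\cdot,t)\|_{L^4(\Om)}\le C.
\end{align}

\subsection{Flattening and reflection}

Fix $x_0\in\bOm$. If $x_0\in\Om$, let $F(z)=x_0+z$ on a disc $B_{R_0}$. If $x_0\in\pd\Om$, let $F$ be a conformal map, smooth up to the boundary, from $B_{R_0}\cap\{z_2\ge0\}$ onto a neighborhood of $x_0$ in $\bOm$. We require that $F$ send the diameter into $\pd\Om$, with $F(0)=x_0$ and $|F'(0)|=1$. Put
\[
a=|F'|^{-2},\qquad \tilde n=n\circ F,\qquad \tilde c=c\circ F,\qquad \rho=\tilde n/a.
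\]
In the boundary case, extend these functions evenly in $z_2$. We take $R_0\le1$ so small that $\frac12\le a\le2$. The function $a$ is Lipschitz. Since $\pd\Om$ is compact, the charts can be chosen so that its Lipschitz constant is bounded by a number $L$ depending only on $\Om$.

To a measure $\mu$ on $\bOm$ we associate its pull-back $\tilde\mu$, to which we add the mirror image in the boundary case. Then $n\,dx$ corresponds to $\rho\,dz$, and $m_*(x_0)\delta_{x_0}$ corresponds to $8\pi\delta_0$ in both cases. Also $\int\rho\le2M$. By the Neumann conditions, the equations
\begin{align}\label{refl}
\pd_t\rho=\nb\cdot(\nb\tilde n-\tilde n\nb\tilde c),\qquad -\Delta\tilde c=\rho-\tilde c/a
\end{align}
hold weakly in the whole disc $B_{R_0}$. For $R\le R_0$, write
\begin{align}\label{split}
\nb\tilde c(z)=-\frac1{2\pi}\int_{B_R}\frac{z-y}{|z-y|^2}\rho(y)\,dy+\nb h_R(z),
\end{align}
where $h_R$ is $\tilde c$ minus the logarithmic potential of $\rho1_{B_R}$. Then $\Delta h_R=\tilde c/a$ in $B_R$, and both $h_R$ and $\tilde c$ are bounded in $L^4(B_R)$. Interior $W^{2,4}$ estimates give
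\begin{align}\label{hbound}
\|\nb h_R\|_{C^{1/2}(B_{R/2})}\le C_R.
\end{align}
For $\phi\in C^{1,1}$ supported in $B_{R/2}$, we obtain
\begin{align}\label{weak}
\frac{d}{dt}\int\phi\rho=\int a\Delta\phi\,\rho
-\frac1{2\pi}\iint_{B_R\times B_R}a(z)\nb\phi(z)\cdot\frac{z-y}{|z-y|^2}\rho(z)\rho(y)
+\int a\nb\phi\cdot\nb h_R\,\rho .
\end{align}

\begin{lemma}\label{lem-equi}
If $\phi\in C^{1,1}$ is supported in $B_{R_0/2}$, then
\begin{align}\label{lip}
\Big|\frac{d}{dt}\int\phi\rho\Big|\le C\|D^2\phi\|_{L^\infty}.
\end{align}
Consequently, for each $\varphi\in C(\bOm)$, the functions $t\mapsto\int_\Om\varphi n$ have a common modulus of continuity for all solutions of mass $M$.
\end{lemma}

\begin{proof}
Take $R=R_0$ in \eqref{weak} and symmetrize the double integral in $z$ and $y$. The new kernel is bounded by the Lipschitz constant of $a\nb\phi$, which gives \eqref{lip}. By a partition of unity, $\varphi$ is a uniform limit of finite sums of functions to which \eqref{lip} applies.
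\end{proof}

In particular, the terminal measure exists whenever $T<\infty$.

The first equation in \eqref{refl} can be written as
\[
\pd_t\tilde n=\nb\cdot(a\nb\tilde n-a\tilde n\nb\tilde c)-\nb a\cdot(\nb\tilde n-\tilde n\nb\tilde c).
\]
Hence, on a parabolic cylinder of radius $\ell\le1$ where $\ell|\nb\tilde c|$ is bounded, $\tilde n$ satisfies the local $L^2$--$L^\infty$ estimate and the Harnack inequality of \cite{AS}, with constants independent of $\ell$.

\begin{lemma}\label{lem-eps}
There is $\varepsilon_0>0$ with the following property. Suppose that $B_r(z_1)\subset B_{R_0/2}$, that $r^2\le t_1\le T$, and that $\int_{B_r(z_1)}\rho\le\varepsilon_0$ for $t\in(t_1-r^2,t_1)$. Then
\[
r^2\tilde n+r|\nb\tilde c|\le C\qquad\text{in }B_{r/4}(z_1)\times(t_1-r^2/4,t_1).
\]
\end{lemma}

\begin{proof}
Let $d(z,t)=\min\{r-|z-z_1|,(t-t_1+r^2)^{1/2}\}$. Given $t_2<t_1$, let $(z_*,t_*)$ maximize $d^2\tilde n$ over $\overline{B_r(z_1)}\times[t_1-r^2,t_2]$. Put $\ell=\tilde n(z_*,t_*)^{-1/2}$.

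Suppose that $d(z_*,t_*)\ge4\ell$. Then $\tilde n\le4\ell^{-2}$ on $B_{2\ell}(z_*)\times[t_*-\ell^2,t_*]$. By \eqref{split} and \eqref{hbound}, $|\nb\tilde c|\le C/\ell$ on $Q=B_\ell(z_*)\times[t_*-\ell^2,t_*]$. The local estimate gives
\[
\ell^{-4}=\tilde n(z_*,t_*)^2\le C\ell^{-4}\iint_Q\tilde n^2\le C\varepsilon_0\ell^{-4},
\]
which is false if $\varepsilon_0$ is small. So $d^2\tilde n\le16$. This bounds $r^2\tilde n$ on $B_{r/2}(z_1)\times(t_1-r^2/4,t_1)$, and \eqref{split} then bounds $r|\nb\tilde c|$.
\end{proof}

\subsection{Quantization}

\begin{proposition}\label{prop-quant}
If $T<\infty$, then \eqref{collapse} holds. The blow-up set $S$ is finite and nonempty, $f>0$ outside $S$, and $m(x)\in m_*(x)\N$ for $x\in S$, where $\N=\{1,2,\dots\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: regular points.} Let $\mu$ be the terminal measure and suppose that $\mu(\{x_0\})=0$. By \eqref{lip}, a small disc in the chart at $x_0$ carries mass less than $\varepsilon_0$ for $t$ near $T$. Lemma \ref{lem-eps} bounds $n$ and $\nb c$ near $x_0$ up to time $T$. The Harnack inequality then bounds $n$ from below there by a positive constant. Conversely, every atom of $\mu$ is a blow-up point. Thus $S$ is the set of atoms of $\mu$, and $\mu$ has a positive, locally bounded density outside $S$. The set $S$ is nonempty because $n$ is unbounded. It remains to show that $m:=\tilde\mu(\{0\})$ belongs to $8\pi\N$ in the chart at a point $x_0\in S$.

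\emph{Step 2: rescaling.} Let $\lambda_j\to0$ and $\rho_j(z,s)=\lambda_j^2\rho(\lambda_jz,T+\lambda_j^2s)$, extended by zero for $|z|\ge R_0/\lambda_j$. Estimate \eqref{lip} is invariant under this scaling. Along a subsequence, $\rho_j(\cdot,s)$ therefore converges vaguely to a finite measure $\omega_s$ on $\R^2$ for every $s<0$. The curve $s\mapsto\omega_s$ satisfies \eqref{lip} and extends continuously to $s=0$, with $\omega_0=m\delta_0$. Testing with a cutoff at scale $R$ gives
\begin{align}\label{tight}
\omega_s(\R^2)=m,\qquad \omega_s(\R^2\setminus B_R)\le C|s|R^{-2}.
\end{align}

\emph{Step 3: the limit is atomic.} Let $E_s$ be the finite set of atoms of $\omega_s$ with mass at least $\varepsilon_0$, and let $\mathcal R=\{(z,s):s\le0,\ z\notin E_s\}$. By \eqref{lip} and Lemma \ref{lem-eps}, the set $\mathcal R$ is open in $\{s\le0\}$. Near each of its points, the rescaled densities and drifts are bounded uniformly for large $j$.

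Suppose that some $z_1\notin E_{s_1}$, with $s_1<0$, lies in the support of $\omega_{s_1}$. By \eqref{tight}, there is $z_2\neq0$ such that $\{z_2\}\times[s_1,0]\subset\mathcal R$. Join $z_1$ to $z_2$ by a path in $\R^2\setminus E_{s_1}$, and tilt this path slightly forward in time. Continuing along $z=z_2$, we get a path in $\mathcal R$ from $(z_1,s_1)$ to $(z_2,0)$ on which time increases strictly. A chain of Harnack inequalities along it bounds $\rho_j$ from below near $(z_2,0)$, uniformly in $j$. This contradicts $\omega_0=m\delta_0$. So $\omega_s$ is supported in $E_s$ for every $s<0$.

\emph{Step 4: each atom has mass $8\pi$.} Choose $s_1<0$ at which $E_s$ has the largest number of points. By continuity, for $s$ near $s_1$ there is exactly one atom near each point of $E_{s_1}$, and there are no others. Denote one of them by $m_1(s)\delta_{\xi(s)}$.

Let $\phi\in C_c^\infty(\R^2)$ equal $1$, $z_1$, $z_2$ or $|z|^2$ near $\xi(s_1)$, and let it vanish near the other atoms. After rescaling and symmetrization, \eqref{weak} reads
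\[
\frac{d}{ds}\int\phi\rho_j=\int\Delta\phi\,\rho_j-\frac1{4\pi}\iint k_\phi\,\rho_j\rho_j+O(\lambda_j),\qquad
k_\phi(z,y)=\frac{(\nb\phi(z)-\nb\phi(y))\cdot(z-y)}{|z-y|^2}.
\]
The kernel $k_\phi$ is bounded and vanishes at infinity. It extends continuously to the points of the support of $\omega_s\otimes\omega_s$, with $k_\phi(\xi,\xi)=\frac12\Delta\phi(\xi)$. So we may pass to the limit and obtain
\[
\frac{d}{ds}\big(m_1\phi(\xi)\big)=m_1\Big(1-\frac{m_1}{8\pi}\Big)\Delta\phi(\xi)+m_1\nb\phi(\xi)\cdot V,
\]
where $V(s)$ is the field of the other atoms at $\xi(s)$. The choice $\phi=1$ shows that $m_1$ is constant. The linear choices give $\xi'=V$. The choice $\phi=|z|^2$ then gives $m_1=8\pi$. By \eqref{tight}, $m\in8\pi\N$.
\end{proof}

Proposition \ref{prop-quant} proves the necessity in Theorem \ref{thm1}.

\section{Instantaneous Blow-up: Critical Mass Case}\label{sec3}

\subsection{A centered moment inequality}

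We use the weight $\psi(x)=(1-|x|^2)_+^2$, which was employed in \cite{BCKZ} for supercritical masses. Let $\omega$ be a finite measure on $\R^2$ with bounded density. For a Lipschitz vector field $Y$ supported in $\overline{B_1}$, put
\[
Q(Y)=-\frac1{2\pi}\iint Y(x)\cdot\frac{x-y}{|x-y|^2}\,d\omega(x)\,d\omega(y),\qquad
I_p=\int_{B_1}|x|^p\,d\omega .
\]

\begin{lemma}\label{lem-moment}
For each $m_0\ge8\pi$ there is $\eta\in(0,1)$ such that the conditions
\[
H:=\int\psi\,d\omega\ge m_0,\qquad \omega(\R^2)\le m_0+\eta,\qquad \int\nb\psi\,d\omega=0
\]
imply
\begin{align}\label{moment}
\int\Delta\psi\,d\omega+Q(\nb\psi)\ge8(H-m_0)+5I_2 .
\end{align}
\end{lemma}

\begin{proof}
Since $H=I_0-2I_2+I_4\le I_0-I_2$, we have
\[
m_0\le I_0\le m_0+\eta,\qquad I_2\le\eta,\qquad \omega(\R^2\setminus B_1)\le\eta .
\]
In $B_1$ we have $\nb\psi=-4x(1-|x|^2)$ and $\Delta\psi=-8+16|x|^2$. For $x,y\in B_1$,
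\begin{align*}
\frac{(\nb\psi(x)-\nb\psi(y))\cdot(x-y)}{|x-y|^2}
&=-4+2(|x|^2+|y|^2)+2\frac{(|x|^2-|y|^2)^2}{|x-y|^2}\\
&\le-4+4\big(|x|^2+|y|^2+|x||y|\big).
\end{align*}
By symmetrization, such pairs contribute at least $(I_0^2-2I_0I_2-I_1^2)/\pi$ to $Q(\nb\psi)$.

Now let $x\in B_1$ and $y\notin B_1$. Because $\int\nb\psi\,d\omega=0$, we may add $y/|y|^2$ to the kernel. We have
\[
\Big|\frac{x-y}{|x-y|^2}+\frac{y}{|y|^2}\Big|=\frac{|x|}{|x-y||y|},\qquad
|\nb\psi(x)|\le8|x|(1-|x|)\le8|x||x-y|.
\]
So these pairs contribute at least $-4\eta I_2/\pi$. If $\mathcal D$ denotes the left side of \eqref{moment}, we conclude that
\begin{align}\label{Dlower}
\mathcal D\ge\frac{I_0}{\pi}(I_0-8\pi)+16I_2-\frac{2I_0I_2+I_1^2+4\eta I_2}{\pi}.
\end{align}

Suppose first that $m_0>8\pi$. Since $I_1^2\le I_0I_2$, we get $\mathcal D\ge8(m_0-8\pi)-C\eta$. The right side of \eqref{moment} is at most $13\eta$, so \eqref{moment} holds for small $\eta$.

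Suppose now that $m_0=8\pi$. Substituting $I_0-8\pi=H-8\pi+2I_2-I_4$ in \eqref{Dlower} gives
\[
\mathcal D\ge8(H-8\pi)+16I_2-\frac{I_0I_4+I_1^2+4\eta I_2}{\pi}.
\]
Write $I_2=I'+I''$, where $I'$ is the contribution of $B_{1/2}$. Then $I_4\le I'/4+I''$ and $I_1\le(I_0I')^{1/2}+2I''$. Hence $I_1^2\le I_0I'+C\sqrt\eta\,I_2$, and
\[
\frac{I_0I_4+I_1^2}{\pi}\le\frac{I_0}{\pi}\Big(\frac54I'+I''\Big)+C\sqrt\eta\,I_2\le(10+C\sqrt\eta)I_2 .
\]
This proves \eqref{moment} for small $\eta$.
\end{proof}

\subsection{The blow-up criterion}

\begin{proposition}\label{prop-crit}
There is $K=K(\Om,M)>0$ with the following property. Let $n_j$ be solutions of mass $M$ with maximal times $T_j$. Let $0\le t_j<T_j$, and suppose that $n_j(\cdot,t_j)\,dx\wto\mu$. If
\begin{align}\label{hyp}
\mu\ge m_*(x_0)\delta_{x_0}+K\,dx\quad\text{in a neighborhood of some }x_0\in\bOm,
\end{align}
then $T_j-t_j\to0$.
\end{proposition}

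\begin{proof}
We may assume that $t_j=0$. Suppose that $T_j>\theta_0>0$ along a subsequence. We work in the chart at $x_0$. Let $m_0=\tilde\mu(\{0\})\in[8\pi,2M]$, and let $\eta$ be given by Lemma \ref{lem-moment}. Choose $R<R_0/4$ such that
\[
\tilde\mu(\overline{B_{2R}}\setminus\{0\})<\eta,\qquad \tilde\mu\ge m_0\delta_0+\tfrac12K\,dz\ \text{ in }B_R .
\]
By \eqref{lip}, there is $\theta\in(0,\theta_0)$ such that, for large $j$ and $0\le t\le\theta$,
\begin{align}\label{small}
\int_{B_R}\rho_j\le m_0+\eta,\qquad \int_{B_R\setminus B_{R/8}}\rho_j\le\eta .
\end{align}

Let $r<R/16$ be a small number, to be fixed below independently of $j$. Define
\[
H(t)=\max_{\xi\in\Xi}\int\psi\Big(\frac{z-\xi}{r}\Big)\rho_j(z,t)\,dz .
\]
Here $\Xi=\overline{B_{R/4}}$ if $x_0\in\Om$, and $\Xi=\overline{B_{R/4}}\cap\{\xi_2=0\}$ if $x_0\in\pd\Om$. Since $\int\psi\,dx=\pi/3$, for large $j$ we have
\begin{align}\label{H0}
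H(0)\ge m_0+\tfrac12Kr^2 .
\end{align}
The function $H$ is Lipschitz. Wherever it is differentiable, $H'$ equals the time derivative of the integral with $\xi$ frozen at a maximizer.

Consider such a time, and suppose that $H\ge m_0$. By \eqref{small}, the disc $B_r(\xi)$ meets $B_{R/8}$, so $|\xi|<R/4$. Let $\omega$ be the image of $\rho_j1_{B_R}\,dz$ under the map $z\mapsto(z-\xi)/r$. Maximality gives $\int\nb\psi\,d\omega=0$. In the boundary case the second component of this integral vanishes by evenness. Thus Lemma \ref{lem-moment} applies to $\omega$.

Put $\hat a(x)=a(\xi+rx)$ and $Y=(\hat a-a(\xi))\nb\psi$. Then \eqref{weak} becomes
\begin{align*}
r^2H'={}&a(\xi)\Big(\int\Delta\psi\,d\omega+Q(\nb\psi)\Big)+\int(\hat a-a(\xi))\Delta\psi\,d\omega+Q(Y)\\
&+r\int\nb\psi(x)\cdot\big[(a\nb h_R)(\xi+rx)-(a\nb h_R)(\xi)\big]\,d\omega(x).
\end{align*}
In the last term we used $\int\nb\psi\,d\omega=0$ once more. We estimate the three error terms.

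The first is at most $8LrI_1$ in absolute value. For the second, note that for $x,y\in B_1$,
\[
|Y(x)-Y(y)|\le C_0Lr(|x|+|y|)|x-y|,\qquad |Y(x)|\le8Lr|x|^2(1-|x|),
\]
with an absolute constant $C_0$. We symmetrize over $B_1\times B_1$, and use the second bound when $y\notin B_1$. This gives $|Q(Y)|\le C_0'LrMI_1$, with $C_0'$ absolute. Since $I_1\le(2MI_2)^{1/2}$, the first two errors together are at most $C_1rI_2^{1/2}$. Here $C_1$ depends only on $\Om$ and $M$, and not on $x_0$, $R$ or $\eta$. By \eqref{hbound}, the third error is at most $C_Rr^{3/2}I_2^{1/2}$. This is at most $rI_2^{1/2}$ if $r$ is small.

Set $K=(C_1+1)^2$. From \eqref{moment} and $a\ge\frac12$ we get
\[
r^2H'\ge4(H-m_0)+\tfrac52I_2-\sqrt K\,rI_2^{1/2}\ge4(H-m_0)-\tfrac1{10}Kr^2 .
\]
So $r^2H'\ge3(H-m_0)$ as long as $H-m_0\ge Kr^2/10$. In view of \eqref{H0}, this condition persists on $[0,\theta]$, and
\[
H(\theta)-m_0\ge\tfrac12Kr^2e^{3\theta/r^2}.
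\]
Fix $r$ so small that the right side exceeds $\eta$. For large $j$, this contradicts \eqref{small}.
\end{proof}

\subsection{A lower bound up to the blow-up time}

The next lemma will provide the density required in \eqref{hyp}. Its constant does not depend on how concentrated the solution is.

\begin{lemma}\label{lem-lower}
Let $\underline n\in C^\infty(\bOm)$ be positive, with $\pd_{\boldsymbol\nu}\underline n=0$. There is $C=C(\underline n,\Om,M)$ such that every solution of mass $M$ with $n_0\ge\underline n$ satisfies
\[
n(\cdot,t)\ge\underline n-Ct^{1/24}\qquad\text{for }0\le t<\min\{T,1\}.
\]
\end{lemma}

\begin{proof}
The function $v=\underline n-n$ solves
\[
\pd_tv=\Delta v-\nb v\cdot\nb c-\Delta\underline n+\nb\underline n\cdot\nb c+n(c-n),\qquad \pd_{\boldsymbol\nu}v=0 .
\]
Test with $v_k=(v-k)_+$, where $k\ge0$. The transport term gives $\frac12\int v_k^2\Delta c\le\frac12\int v_k^2c$. On $\{v>0\}$, both $n$ and $v_k$ are at most $\max\underline n$. Let $e_k(t)=|\{v(\cdot,t)>k\}|$. By \eqref{cbound}, H\"older's inequality and the embedding $H^1\subset L^{24}$,
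\[
\frac12\frac{d}{dt}\int v_k^2+\int|\nb v_k|^2\le C\int(1+c+|\nb c|)v_k\le C\|v_k\|_{L^3}\le C\|v_k\|_{H^1}\,e_k^{7/24}.
\]
Fix $t_1<\min\{T,1\}$ and put $\Phi(k)=\int_0^{t_1}e_k\,dt$. Since $v_k(\cdot,0)=0$, Gronwall's and H\"older's inequalities give
\[
\sup_{t\le t_1}\int v_k^2+\int_0^{t_1}\!\!\int|\nb v_k|^2\le C\Phi(k)^{7/12}.
\]
Ladyzhenskaya's inequality then yields
\[
(k'-k)^4\Phi(k')\le\int_0^{t_1}\!\!\int v_k^4\le C\Phi(k)^{7/6}\qquad\text{for }k'>k\ge0 .
\]
By Stampacchia's iteration lemma \cite{Stampacchia}, $\Phi(k)=0$ for $k\ge C\Phi(0)^{1/24}$. Finally, $\Phi(0)\le|\Om|t_1$.
\end{proof}

\section{The Choice of Initial Data}\label{sec4}

Fix $\cA$ and $f$ as in Theorem \ref{thm2}, and put
\[
m_i=m_*(y_i),\qquad N=\sum_ik_i,\qquad M_0=\sum_ik_im_i,\qquad M=M_0+\int_\Om f .
\]
Let $K$ be the constant of Proposition \ref{prop-crit}.

\subsection{The parameter space}

For small $\varrho>0$, let $U_i\subset\bOm$ be the part $\{|z|<5\varrho\}$ of the chart at $y_i$. These sets are disjoint. We identify a point of $U_i$ with its coordinate $z$. Thus $U_i$ is a disc if $y_i\in\Om$, and a half-disc containing its diameter if $y_i\in\pd\Om$. Put $d_i=2$ in the first case and $d_i=1$ in the second, and regard $\R^1$ as the axis $\{z_2=0\}$. Let
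\[
D_i=\{p\in\R^{d_i}:|p|<4\varrho\},\qquad D_i'=\{p\in\R^{d_i}:|p|\le2\varrho\}.
\]
These are subsets of $U_i$, and $m_*=m_i$ on $D_i$.

If $\varrho$ is small, there is a positive $\underline n\in C^\infty(\bOm)$ with
\begin{align}\label{under}
\pd_{\boldsymbol\nu}\underline n=0,\qquad \int_\Om\underline n=\int_\Om f,\qquad \underline n\ge K+1\ \text{ on }\bigcup_iU_i .
\end{align}
Moreover, we can arrange that $\|\underline n-f\|_{L^1}\to0$ as $\varrho\to0$. To see this, approximate $f$ by a smooth positive function that is constant near $\pd\Om$. Add $2(K+1)$ times cutoffs of the sets $U_i$, chosen even in the boundary charts, and normalize the mass. We keep $\varrho$ and $\underline n$ fixed until the end of the proof.

Let $\Sigma_i$ be the one-point compactification of $D_i$, which is a smooth sphere of dimension $d_i$. Let $\Sigma$ be the disjoint union of the $\Sigma_i$. Assign to each $\alpha\in\{1,\dots,N\}$ an index $i(\alpha)$, so that each $i$ is used exactly $k_i$ times. Our parameter space is
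\begin{align}\label{X}
X=\Big\{\sigma=\sum_{\alpha=1}^Nt_\alpha\delta_{p_\alpha}:\ p_\alpha\in\Sigma_{i(\alpha)},\ t_\alpha\ge0,\ \sum_\alpha t_\alpha=1\Big\}.
\end{align}
With the weak topology of measures on $\Sigma$, it is a compact metrizable space. An element of $X$ has at most $k_i$ atoms in $\Sigma_i$.

Let $\chi:\Sigma\to[0,1]$ be continuous, equal to $1$ on each $D_i'$, and supported in the sets $\{p\in D_i:|p|\le3\varrho\}$. Then $\chi\sigma$ can be viewed as a measure on $\bOm$, and it depends continuously on $\sigma$. Let $\beta\ge0$ be a smooth function on $\R^2$, supported in $B_1$, with $\beta(0)>0$. For $\lambda>0$ and $p\in\bOm$, let $\beta_\lambda(\cdot,p)$ be the function $\beta((\cdot-p)/\lambda)$ in the original variables, normalized to have integral one over $\Om$. We define
\begin{align}\label{data}
n_0^\sigma(x)=\underline n(x)+M_0\int_\Sigma\Big(\chi(p)\beta_\lambda(x,p)+\frac{1-\chi(p)}{|\Om|}\Big)\,d\sigma(p).
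\end{align}
So a bump whose center moves to the edge of $D_i$ dissolves into the background.

The function $n_0^\sigma$ is smooth, has mass $M$, and satisfies $n_0^\sigma\ge\underline n$. For fixed $\lambda$, the map $\sigma\mapsto n_0^\sigma$ is continuous into $C(\bOm)$. If $\lambda_j\to0$ and $\sigma_j\to\sigma$, then
\begin{align}\label{limitdata}
n_0^{\sigma_j}\,dx\wto M_0\chi\sigma+(\underline n+\text{a nonnegative constant})\,dx .
\end{align}
Let $T_\sigma$ be the maximal time of the solution with datum \eqref{data}. When it is finite, let $S_\sigma$ be the blow-up set and $\mu_\sigma$ the terminal measure. The dependence on $\lambda$ is suppressed in the notation.

\subsection{Behavior for short times}

For $E\subset\bOm$, let $E_\eta$ be its open $\eta$-neighborhood in $\bOm$.

\begin{lemma}\label{lem-local}
For every $\eta>0$ there is $\tau_0>0$ such that, if $\lambda\le\tau_0$ and $T_\sigma\le\tau_0$, then
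\begin{align}\label{local}
\mu_\sigma(E)\le M_0(\chi\sigma)(E_\eta)+\eta\qquad\text{for every }E\subset S_\sigma .
\end{align}
\end{lemma}

\begin{proof}
Otherwise \eqref{local} fails for sequences $\lambda_j\to0$, $\sigma_j\to\sigma$ and $E^j\subset S_{\sigma_j}$, with $T_{\sigma_j}\to0$. Each $E^j$ is nonempty and has at most $M/4\pi$ points. So we may assume that $E^j$ converges to a finite set $E$. By Lemma \ref{lem-equi}, the measures $\mu_{\sigma_j}$ converge to the limit in \eqref{limitdata}. Therefore
\[
\limsup_j\mu_{\sigma_j}(E^j)\le M_0(\chi\sigma)(E)\le\liminf_jM_0(\chi\sigma_j)(E^j_\eta),
\]
a contradiction.
\end{proof}

Let $X_*$ be the set of those $\sigma\in X$ for which
\[
M_0\,\sigma(\{p\})\ge m_i\quad\text{for some $i$ and some }p\in D_i'.
\]
This set is closed. Since $M_0=\sum_ik_im_i$, we have the following observation:
\begin{align}\label{pigeon}
\text{if all atoms of $\sigma$ lie in }\textstyle\bigcup_iD_i',\text{ then }\sigma\in X_* .
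\end{align}

\begin{lemma}\label{lem-fast}
We have $\sup_{\sigma\in X_*}T_\sigma\to0$ as $\lambda\to0$.
\end{lemma}

\begin{proof}
Let $\lambda_j\to0$ and $\sigma_j\to\sigma$ in $X_*$. By \eqref{under}, the limit in \eqref{limitdata} satisfies \eqref{hyp} at the corresponding point $p$. Proposition \ref{prop-crit} gives $T_{\sigma_j}\to0$.
\end{proof}

\subsection{Choice of the constants and continuity}

Choose points $q_\alpha\in D_{i(\alpha)}$ and a radius $r_1>0$ such that the coordinate discs $\{|z-q_\alpha|\le2r_1\}$ lie in $\{|z|\le\varrho\}$ and, for each fixed $i(\alpha)$, are pairwise disjoint. The remaining constants are fixed in the following order.
\begin{itemize}
\item Take $\eta\in(0,\min\{1,\varrho\})$ so small that the following holds. Any point of $\bOm$ within distance $\eta$ of a point $z\in U_i$ with $|z|\le3\varrho$ lies in $U_i$, at coordinate distance less than $r_1/8$ from $z$.
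\item Take $\tau<\min\{1,\varrho,\tau_0\}$, with $\tau_0$ from Lemma \ref{lem-local}, so small that $C\tau^{1/24}\le1$ in Lemma \ref{lem-lower}.
\item Take $\lambda\le\min\{\eta,\tau_0\}$ so small that
\begin{align}\label{fast}
T_\sigma\le\tau/2\qquad\text{for all }\sigma\in X_* .
\end{align}
\end{itemize}
The family \eqref{data} is now fixed. Put $X_\tau=\{\sigma\in X:T_\sigma\le\tau\}$. This set is compact, because $T_\sigma$ is lower semicontinuous. Every $\sigma\in X_\tau$ satisfies
\begin{align}
&\text{each point of $S_\sigma$ is at coordinate distance less than $r_1/8$ from an atom of }\chi\sigma,\label{near}\\
&\mu_\sigma(S_\sigma)\le M_0 .\label{total}
\end{align}
Indeed, \eqref{near} follows from \eqref{local} applied to a single point, which carries mass at least $4\pi>\eta$. Taking $E=S_\sigma$ gives $\mu_\sigma(S_\sigma)\le M_0+\eta$. This implies \eqref{total}, because both $\mu_\sigma(S_\sigma)$ and $M_0$ belong to $4\pi\N$.

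\begin{lemma}\label{lem-cont}
Let $\sigma_j\in X$ converge to $\sigma\in X_\tau$. Then $T_{\sigma_j}\to T_\sigma$ and $\mu_{\sigma_j}\wto\mu_\sigma$. Moreover, every limit of points $x_j\in S_{\sigma_j}$ belongs to $S_\sigma$.
\end{lemma}

\begin{proof}
By continuous dependence, there are times $t_j<\min\{T_\sigma,T_{\sigma_j}\}$ with $t_j\to T_\sigma$ at which the two solutions differ by $o(1)$ uniformly on $\bOm$. Hence the solution with parameter $\sigma_j$, evaluated at time $t_j$, converges weakly to $\mu_\sigma$.

By Lemma \ref{lem-lower} and \eqref{under}, $\mu_\sigma\ge K\,dx$ on each $U_i$. By \eqref{near}, any $x_0\in S_\sigma$ lies in some $U_i$. So $\mu_\sigma$ satisfies \eqref{hyp}, and Proposition \ref{prop-crit} gives $T_{\sigma_j}-t_j\to0$. Lemma \ref{lem-equi} now shows that $\mu_{\sigma_j}\wto\mu_\sigma$.

Finally, $\mu_{\sigma_j}\ge4\pi\delta_{x_j}$. So any limit of the $x_j$ is an atom of $\mu_\sigma$.
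\end{proof}

\section{Degree Argument: Existence of Solutions}\label{sec5}

For $s\in(0,1]$, we regard $sq_\alpha$ as a point of $D_{i(\alpha)}$. These $N$ points are distinct, and $sq_\alpha\to y_{i(\alpha)}$ as $s\to0$. The goal of this section is the following statement about the fixed family \eqref{data}.

\begin{proposition}\label{prop-simple}
For each $s_0\in(0,1)$ there is $\sigma\in X_\tau$ whose collapse measure is $\sum_\alpha m_{i(\alpha)}\delta_{s_0q_\alpha}$.
\end{proposition}

\subsection{The reduced equations}

Let $\zeta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. On $U_{i(\alpha)}$ put
\[
\zeta_\alpha^s(z)=\zeta\Big(\frac{|z-sq_\alpha|}{sr_1}\Big),
\]
and extend it by zero. For fixed $s$, these functions have disjoint supports. Their restrictions to the sets $D_i$ extend by zero to continuous functions on $\Sigma$. On $U_i$, let $P$ be the orthogonal projection onto $\R^{d_i}$.

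Let $\sigma\in X$, let $\kappa$ be a probability measure on $\bOm$, and let $\theta\in[0,1]$. With $\gamma=(1-\theta)\sigma+\theta\kappa$, define
\[
w_\alpha=\int\zeta_\alpha^s\,d\gamma,\qquad b_\alpha=\int\zeta_\alpha^s(z)\,(Pz-sq_\alpha)\,d\gamma\in\R^{d_{i(\alpha)}},
\]
and
\begin{align}\label{Theta}
\Theta(\sigma,\kappa,\theta,s)=(b_1,\dots,b_N,\,w_2-w_1,\dots,w_N-w_1)\in\R^d,\qquad d=\sum_ik_id_i+N-1 .
\end{align}
These quantities are continuous in all their arguments. The pair $(\theta,s)$ will range over the arc
\[
\Lambda=\big([0,1]\times\{1\}\big)\cup\big(\{1\}\times[s_0,1]\big),
\]
which runs from $(0,1)$ to $(1,s_0)$.

We call $(\sigma,\kappa,\theta,s)$ \emph{balanced} if $\sigma\in X_\tau$, $\kappa$ is supported in $S_\sigma$, $(\theta,s)\in\Lambda$, and
\[
\Theta=0,\qquad w_\alpha\ge\frac1{2N}\ \text{ for all }\alpha .
\]
The next lemma is the a priori estimate for the degree argument.

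\begin{lemma}\label{lem-bal}
If $(\sigma,\kappa,\theta,s)$ is balanced, then $T_\sigma\le\tau/2$ and $w_\alpha=1/N$ for all $\alpha$. If $\theta=0$, then $\sigma=\sigma_0:=\frac1N\sum_\alpha\delta_{q_\alpha}$. If $\theta=1$, then the collapse measure is $\sum_\alpha m_{i(\alpha)}\delta_{sq_\alpha}$.
\end{lemma}

\begin{proof}
\emph{Case 1: $s=1$.} Since $w_\alpha>0$, the support of $\zeta^1_\alpha$ contains an atom of $\sigma$ or a point of $S_\sigma$. By \eqref{near}, in either case $\sigma$ has an atom $p_\alpha$ with $|p_\alpha-q_\alpha|<2r_1$. These $N$ atoms are distinct, so $\sigma$ has no others. By \eqref{pigeon} and \eqref{fast}, $T_\sigma\le\tau/2$.

By \eqref{near}, every point in the support of $\gamma$ is within $r_1/8$ of some $p_{\alpha'}$. If the point lies in the support of $\zeta_\alpha^1$, then $\alpha'=\alpha$. The equation $b_\alpha=0$ says that $q_\alpha$ is an average of the projections of such points. Since $Pp_\alpha=p_\alpha$, we get $|p_\alpha-q_\alpha|\le r_1/8$. Thus $\gamma$ is supported in the discs $\{|z-q_\alpha|\le r_1/4\}$, on which $\zeta_\alpha^1=1$. Hence $\sum w_\alpha=1$, and so $w_\alpha=1/N$.

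If $\theta=0$, then $w_\alpha=\sigma(\{p_\alpha\})$ and $b_\alpha=w_\alpha(p_\alpha-q_\alpha)$. So $\sigma=\sigma_0$.

\emph{Case 2: $\theta=1$.} Now the support of each $\zeta^s_\alpha$ contains a point $x_\alpha\in S_\sigma$. It carries mass at least $m_{i(\alpha)}$. These lower bounds add up to $M_0$. By \eqref{total}, the $x_\alpha$ are therefore all the blow-up points, and each has mass exactly $m_{i(\alpha)}$.

If $y_{i(\alpha)}\in\pd\Om$, this mass is $4\pi$, so $x_\alpha\in\pd\Om$. Thus $Px_\alpha=x_\alpha$ in all cases, and $b_\alpha=0$ gives $x_\alpha=sq_\alpha$. It follows that $\sum w_\alpha=1$, so $w_\alpha=1/N$.

It remains to show that $\sigma\in X_*$, since \eqref{fast} then gives $T_\sigma\le\tau/2$. Applying \eqref{local} to the blow-up points in $U_i$, we find
\[
M_0\,\sigma(D_i')\ge k_im_i-\eta>(k_i-1)m_i\qquad\text{for every }i.
\]
If, for some $i$, the measure $\sigma$ has fewer than $k_i$ atoms in $D_i'$, then one of them has $M_0\sigma(\{p\})\ge m_i$. Otherwise all atoms of $\sigma$ lie in $\bigcup_iD_i'$, and \eqref{pigeon} applies.
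\end{proof}

\subsection{Simple collapses at prescribed points}

\begin{proof}[Proof of Proposition \ref{prop-simple}]
The set $S_\sigma$ need not depend continuously on $\sigma$. We replace it by an approximate selection, as in \cite{Cellina}. Fix a metric on $X$. For $\delta>0$, cover $X_\tau$ by finitely many balls of radius $\delta$ with centers $\sigma^h\in X_\tau$. Take a subordinate partition of unity $\{\vartheta_h\}$, choose $x^h\in S_{\sigma^h}$, and let
\[
\kappa^\delta_\sigma=\sum_h\vartheta_h(\sigma)\,\delta_{x^h},\qquad\sigma\in X_\tau .
\]
This probability measure depends continuously on $\sigma$. By Lemma \ref{lem-cont}, if $\delta_j\to0$ and $\sigma_j\to\sigma$, then every weak limit of $\kappa^{\delta_j}_{\sigma_j}$ is supported in $S_\sigma$.

Put $\Theta^\delta(\sigma,\theta,s)=\Theta(\sigma,\kappa^\delta_\sigma,\theta,s)$, and evaluate $w_\alpha$ at the same arguments. Define
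\begin{align*}
\mathcal K^\delta&=\Big\{(\sigma,\theta,s)\in X_\tau\times\Lambda:\ w_\alpha\ge\tfrac1{2N}\text{ for all }\alpha\Big\},\\
\mathcal U^\delta&=\Big\{(\sigma,\theta,s)\in X_\tau\times\Lambda:\ T_\sigma<\tau,\ w_\alpha>\tfrac1{2N}\text{ for all }\alpha\Big\}.
\end{align*}
The set $\mathcal K^\delta$ is compact. By Lemma \ref{lem-cont}, $\mathcal U^\delta$ is open in $X\times\Lambda$.

Any sequence of zeros of $\Theta^{\delta_j}$ in $\mathcal K^{\delta_j}$, with $\delta_j\to0$, has a subsequence that converges, together with the measures $\kappa^{\delta_j}_{\sigma_j}$, to a balanced quadruple. By Lemmas \ref{lem-cont} and \ref{lem-bal}, along this subsequence $\lim T_{\sigma_j}\le\tau/2$ and $w_\alpha\to1/N$. Consequently, for small $\delta$, all zeros of $\Theta^\delta$ in $\mathcal K^\delta$ lie in $\mathcal U^\delta$. So the zero set of $\Theta^\delta$ in $\mathcal U^\delta$ is compact.

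At the endpoint $(\theta,s)=(0,1)$, the map does not involve $\kappa$. By Lemma \ref{lem-bal}, its only possible zero in $\mathcal U^\delta$ is $\sigma_0$. This is indeed a zero, and it lies in $\mathcal U^\delta$ by \eqref{pigeon} and \eqref{fast}. Near $\sigma_0$, in the coordinates $(p_\alpha,t_\alpha)$ of \eqref{X}, the map is
\[
\big(t_1(p_1-q_1),\dots,t_N(p_N-q_N),\,t_2-t_1,\dots,t_N-t_1\big).
\]
Its derivative at $\sigma_0$ is invertible.

Lemma \ref{lem-parity} now gives a zero of $\Theta^\delta$ in $\mathcal U^\delta$ with $(\theta,s)=(1,s_0)$. Letting $\delta\to0$, we obtain a balanced quadruple with $\theta=1$ and $s=s_0$. Lemma \ref{lem-bal} identifies its collapse measure.
\end{proof}

\subsection{Merging the points: proof of Theorems \ref{thm1} and \ref{thm2}}

Let $s_j\to0$, and let $\sigma_j\in X_\tau$ be given by Proposition \ref{prop-simple} with $s_0=s_j$. Since $X_\tau$ is compact, we may assume that $\sigma_j\to\sigma\in X_\tau$. By Lemma \ref{lem-cont}, $\mu_{\sigma_j}\wto\mu_\sigma$. On the other hand,
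\[
\mu_{\sigma_j}\ge\sum_\alpha m_{i(\alpha)}\delta_{s_jq_\alpha}\wto\sum_ik_im_i\delta_{y_i}=\cA .
\]
Hence $\mu_\sigma\ge\cA$. By \eqref{total}, the atoms of $\mu_\sigma$ have total mass at most $M_0=\cA(\bOm)$. So the solution with datum $n_0^\sigma$ has collapse measure exactly $\cA$ and blow-up set $\{y_1,\dots,y_l\}$. Its blow-up time is at most $\tau<\varrho$.

The function $n_0^\sigma-\underline n$ is nonnegative and has mass $M_0$. Apply \eqref{local} with $E=\{y_i\}$, and recall that $\lambda\le\eta<\varrho$. We see that this function has mass at least $k_im_i-\varrho$ in $U_i$. Now repeat the construction for a sequence $\varrho\to0$. The sets $U_i$ shrink to the points $y_i$, and $\underline n\to f$ in $L^1(\Om)$. So the data converge weakly to $\cA+f\,dx$. The blow-up times tend to zero, so by Lemma \ref{lem-equi} the terminal measures have the same limit. This proves Theorem \ref{thm2}.

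Taking for $f$ the constant $(M-\cA(\bOm))/|\Om|$ gives the sufficiency in Theorem \ref{thm1}. The necessity is Proposition \ref{prop-quant}. \qed

\appendix
\section{Degree Modulo Two on the Space of Barycenters}\label{appA}

Let $X$ be the space \eqref{X} and let $d$ be as in \eqref{Theta}. Denote by $X^\circ$ the set of those $\sigma\in X$ that have $N$ distinct atoms. It is open in $X$. The positions and the weights are local coordinates on it, so $X^\circ$ is a smooth manifold of dimension $d$ without boundary.

If $\sigma\in X\setminus X^\circ$, then, after merging two coincident atoms if necessary, $\sigma$ can be written as in \eqref{X} with some $t_\alpha=0$. This representation does not depend on $p_\alpha$. So $X\setminus X^\circ$ is covered by the images of finitely many products of spheres and simplices, of dimension
\begin{align}\label{codim}
d-1-d_{i(\alpha)}\le d-2 .
\end{align}

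\begin{lemma}\label{lem-parity}
Let $\mathcal U$ be open in $X\times[0,1]$, and let $\Theta:\mathcal U\to\R^d$ be continuous with compact zero set $Z$. Suppose that $\Theta(\cdot,0)$ has exactly one zero $\sigma_0$, that $\sigma_0\in X^\circ$, and that $\Theta(\cdot,0)$ is a local diffeomorphism at $\sigma_0$. Then $\Theta(\cdot,1)$ has a zero.
\end{lemma}

\begin{proof}
Suppose not. Choose an open neighborhood $\mathcal V$ of $Z$ whose closure lies in $\mathcal U$ and does not meet $X\times\{1\}$. We may also assume that $\mathcal V_0=\{\sigma:(\sigma,0)\in\mathcal V\}$ is compactly contained in a coordinate ball about $\sigma_0$. There is $\epsilon>0$ such that $|\Theta|\ge2\epsilon$ on the boundary $\pd\mathcal V$ relative to $X\times[0,1]$.

By the Stone--Weierstrass theorem, there is a map $\Theta'$ with $|\Theta'-\Theta|<\epsilon$ on $\overline{\mathcal V}$, whose components are polynomials in $u\in[0,1]$ and in finitely many moments $\int g\,d\sigma$ with $g\in C^\infty(\Sigma)$. This map is smooth in the variables $(p_\alpha,t_\alpha,u)$. By \eqref{codim}, the image of $(X\setminus X^\circ)\times[0,1]$ under $\Theta'$ has measure zero in $\R^d$. By Sard's theorem, we can choose $b$ outside this image, with $|b|<\epsilon$, that is a regular value of $\Theta'$ both on $X^\circ\times(0,1)$ and on $X^\circ\times\{0\}$.

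The set $\{\Theta'=b\}\cap\overline{\mathcal V}$ is compact. It avoids $\pd\mathcal V$ and lies in $X^\circ\times[0,1)$. So it is a compact one-dimensional manifold whose boundary consists of its points with $u=0$. The number of these points is therefore even. But this number has the parity of the Brouwer degree
\[
\deg\big(\Theta'(\cdot,0),\mathcal V_0,b\big)=\deg\big(\Theta(\cdot,0),\mathcal V_0,0\big)=\pm1 ,
\]
a contradiction.
\end{proof}

\end{document}
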